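\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\stat}[2]{\par\medskip\noindent\textbf{#1.} {\itshape #2}\par\medskip}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1.}\par\nobreak\smallskip}

\title[Extension of local equivalences]{Extension of local equivalences between real analytic boundaries to proper holomorphic correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given two bounded domains in $\C^n$, $n\ge2$, with simply connected real analytic boundaries, we prove that every local equivalence of the boundaries extends to a proper holomorphic correspondence. Neither pseudoconvexity nor algebraicity is assumed. For boundaries without infinitesimal automorphisms, simple connectivity is not needed.
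\end{abstract}

\maketitle

\section{Introduction}

A \emph{proper holomorphic correspondence} between bounded domains $D,D'\subset\C^n$ is an analytic subset of $D\times D'$ of pure dimension $n$ whose two projections are proper. A \emph{local equivalence} is a germ of biholomorphism that sends a piece of $\partial D$ into $\partial D'$. Throughout, $n\ge2$.

Poincar\'e and Alexander [1] showed that a local equivalence of the sphere extends to an automorphism of the ball. Pinchuk [17] proved the same extension property for strongly pseudoconvex domains with simply connected real analytic boundaries; see also [21], [15]. When the Levi form degenerates, mappings no longer suffice. The Thullen domains
\[
\mathcal E_k=\{(z,w)\in\C^2 : |z|^{2k}+|w|^2<1\}
\]
are all sent onto the ball by $\varphi_k(z,w)=(z^k,w)$, and the local equivalence $(z^{2/3},w)$ from $\mathcal E_2$ to $\mathcal E_3$ extends only as a correspondence.

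Building on [22] and [19], Shafikov [20] obtained an extension as a proper correspondence when $\partial D$ is real analytic and simply connected and $\partial D'$ is real \emph{algebraic}. Algebraicity makes the Segre varieties of the target global. It is a severe restriction, since most real analytic hypersurfaces are not even locally equivalent to algebraic ones [10]. As far as we know, the problem has remained open for real analytic boundaries that are neither algebraic nor strongly pseudoconvex. The purpose of this article is to solve it.

\stat{Theorem 1}{Let $D,D'\subset\C^n$ be bounded domains with connected, simply connected, smooth real analytic boundaries. Then every local equivalence from $\partial D$ to $\partial D'$ extends to a proper holomorphic correspondence between $D$ and $D'$.}

The topological hypothesis is needed only in the presence of symmetries.

\stat{Theorem 2}{Let $D,D'\subset\C^n$ be bounded domains with connected smooth real analytic boundaries. Suppose that $\partial D$ has no nonzero germ of infinitesimal CR automorphism at some Levi nondegenerate point. Then the conclusion of Theorem 1 holds.}

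In contrast with the algebraic case, it is not enough in Theorem 1 that $\partial D$ alone be simply connected: Burns and Shnider [4] give a counterexample with $D$ the ball. Some hypothesis is also needed in Theorem 2. Indeed, the infinitely valued map $(z,w^{1/\sqrt2})$ is a local equivalence between the boundaries of $\{\log^2|z|+\log^2|w|<1\}$ and $\{\log^2|z|+2\log^2|w|<1\}$.

Our approach has a parallel in the work of Kim, Landucci and Spiro [14]. They show that a map onto the ball factors through $\varphi_k$ near a regular boundary branch point. They then carry this factorization along the boundary and interpret it as a correspondence. Here the analogue of $\varphi_k$ is the Segre map, which is available at every point of every real analytic boundary, and we continue the induced isomorphisms between the quotients.

Several ideas are borrowed. Iterated Segre maps are due to Baouendi, Ebenfelt and Rothschild [3]. The use of global Killing fields to rigidify a structure follows Nomizu and Gromov [12]. The identity (5.1) below plays the part of Calabi's diastasis [5]. The homological invariant in 5.5 Proposition is modeled on the Sah--Arnoux--Fathi invariant of interval exchanges [2].

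\section{Organization of the paper}

Section 3 fixes notation and collects the known results that we use. In Section 4 we show that infinitesimal automorphisms continue meromorphically along the boundary. We also show that a local equivalence has a finitely valued continuation whenever it can be rigidified by meromorphic data (4.4 Theorem). This suffices unless the Lie algebra of infinitesimal automorphisms has a nontrivial center. Section 5 treats that case. A central field gives a uniform radius of extension (5.2 Proposition), and this leads to an alternative. Either some equivalences contract, which produces new rigidifying data, or they form a proper family, whose periods are discrete by simple connectivity. Section 6 passes from the boundary to the domains.

\section{Basic terminology and notation}

\subsection{Hypersurfaces and Segre varieties}
Put $M=\partial D$ and $M'=\partial D'$. Primes denote objects attached to $M'$. Let $\rho(Z,\bar Z)$ be a real analytic defining function of $M$. Write $\M=\{\rho(Z,\zeta)=0\}$ for the complexification and $Q_Z=\{W:\rho(W,\bar Z)=0\}$ for the Segre varieties. Near each point of $M$ there are normal coordinates $Z=(z,w)$, $\zeta=(\chi,\eta)$ in which $\M$ is given by either of the equations
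\[
w=Q(z,\chi,\eta),\qquad \eta=\bar Q(\chi,z,w),
\]
with $Q(0,\chi,\eta)=Q(z,0,\eta)=\eta$.

Being compact, $M$ contains no germ of a complex curve [7]. It has strictly convex points, so the set $S$ of Levi nondegenerate points is the complement of a proper analytic subset. An \emph{infinitesimal automorphism} is a holomorphic or meromorphic vector field whose real part is tangent to $M$.

\subsection{Reduced charts}
Since $M$ contains no curves, the Segre map $Z\mapsto Q_Z$ is finite. Finitely many Taylor coefficients of $\bar Q(\cdot,Z)$ have the same fibers ([8], [3]). Let $X$ be the normalization of their image. We obtain a finite open map $\pi$ from a neighborhood of a given point of $M$ onto $X$. Its generic fibers are the sets of points with a common Segre variety. We call $X$ a \emph{reduced chart} and embed it in some $\C^L$. At a weakly pseudoconvex point of $\partial\mathcal E_k$, the map $\pi$ is $\varphi_k$.

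For $x\in M$, the germ $(X,\pi x)$ depends only on $(M,x)$. Segre varieties $Q_\xi$ make sense for $\xi\in X$, and $\xi\mapsto Q_\xi$ is finite-to-one and generically injective. The product of the values of $\rho$ over the fibers of $\pi$ is a Hermitian holomorphic function $r$, and $r(\pi Z,\overline{\pi W})=0$ exactly when $\rho(Z,\bar W)=0$. An \emph{isomorphism of reduced germs} is a biholomorphism $(X,\pi x)\to(X',\pi'x')$ that carries the relation $r=0$ to $r'=0$. Every local equivalence induces one.

Let $B\subset M$ be the set where $\pi$ is not locally biholomorphic. It is disjoint from $S$. It is locally the trace on $M$ of a proper complex analytic set, so $\dim B\le 2n-3$.

\subsection{Definable sets}
\emph{Definable} means globally subanalytic. We use analytic cell decomposition, curve selection, definable choice and triviality, and the finite generation of homology [9].

We also use Paw\l ucki's Puiseux theorem [16]. Let $g$ be a bounded definable function, analytic on the side $s>0$ of a real analytic hypersurface $\{s=0\}$ with coordinates $y$. Then, near a generic point of the hypersurface, $g$ is an analytic function of $(y,s^{1/q})$ for some integer $q$.

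\subsection{Normal forms and markings}
A \emph{frame} $e$ at $x\in S$ is a polynomial map $A$ of degree at most two such that $A(0)=x$, $dA(0)$ is invertible, and $A^{-1}(M)$ has the form
\[
\operatorname{Im}w=\langle z,z\rangle+(\text{terms of weight}\ge3)
\]
with a standard nondegenerate Hermitian form. By Chern and Moser [6], a frame determines a chart $N_e$ that puts $M$ in normal form and depends real analytically on $e$. The local equivalences at points of $S$ are exactly the maps $N_{e'}N_e^{-1}$ for which the two normal forms agree. They are determined by their $2$-jets, and so are holomorphic infinitesimal automorphisms. The Taylor coefficients of $N_e$ and of the normal form are rational in $A,\bar A$ and the jets of $\rho$ at $x$. Their denominators are powers of one fixed expression that does not vanish on frames.

A \emph{marking} consists of two finite lists of meromorphic functions or vector fields, defined near $M$ and near $M'$. A local equivalence is \emph{marked} if it carries the first list to the second. Let $G(x)$ be the set of marked equivalences $f$ at $x\in S$ such that the lists are holomorphic at $x$ and $f(x)$. Let $G$ be the union of the $G(x)$.

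The set $G$ is definable, as a set of $k$-jets for any $k\ge2$. To see this, note that after clearing denominators it is cut out, in the space of pairs of frames, by countably many equations. These are polynomial in the frames, with coefficients analytic on compact pieces of $M\times M'$. By Frisch's Noetherianity theorem [11], finitely many of them suffice.

\subsection{Finite continuation}
We say that a local equivalence $f$ has \emph{finite continuation} if there is a closed set $\Sigma\subset M$, of zero $(2n-2)$-dimensional Hausdorff measure, with the following property. Starting at a nearby point outside $\Sigma$, the germ $f$ continues as a local equivalence along all paths in $M\setminus\Sigma$, and the germs so obtained form a finite covering of $M\setminus\Sigma$. Such a set $\Sigma$ does not disconnect $M$.

\section{Continuation of rigid equivalences}

We begin with a general consequence of reflection in Segre varieties.

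\stat{4.1 Proposition}{Every $p\in M$ has a connected neighborhood $U$ with the following property. Let $u$ be a germ of holomorphic map at a point $q\in U\cap M$. Suppose that on $\M$, near $(q,\bar q)$,
\[
u(Z)=\Phi\bigl(Z,\zeta,j^k\bar u(\zeta)\bigr).\tag{4.1}
\]
Here $\Phi$ is a quotient of polynomials in the jet, whose coefficients are holomorphic on the coordinate neighborhood of $(p,\bar p)$, and the denominator is nonzero at the base point. Then $u$ extends meromorphically to $U$.}

\begin{proof}
For $t=(t_1,\dots,t_4)$ in a fixed polydisc of $(\C^{n-1})^4$, put
\begin{gather*}
\zeta_1=(t_1,\bar Q(t_1,q)),\qquad Z_2=(t_2,Q(t_2,\zeta_1)),\\
\zeta_3=(t_3,\bar Q(t_3,Z_2)),\qquad v_q(t)=(t_4,Q(t_4,\zeta_3)).
\end{gather*}
Differentiating (4.1) along $\M$ expresses every jet of $u$ at $Z$ through a jet of $\bar u$ at $\zeta$. The conjugate identities hold as well. Apply these four times near the constant chain $(q,\bar q,q,\bar q,q)$. It follows that $u\circ v_q$ extends to a meromorphic map $\Xi$ on the whole polydisc. By the identity theorem, $\Xi$ is locally constant on the fibers of $v_q$ wherever $v_q$ is a submersion.

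On the connected set $\Pi_q=\{t_3=t_1,\ t_4=z(q)\}$, which contains the constant chain, we have $v_q\equiv q$. Hence $\Xi=u\circ v_q$ near all of $\Pi_q$.

Since $M$ contains no complex hypersurface, there are small $t_1,t_2$ with $Q_\chi(t_2,t_1,0)\ne0$. Differentiating the identity $\bar Q(\chi,z,Q(z,\chi,0))=0$ in $\chi$ shows that $v_p$ is a submersion at $t^0=(t_1,t_2,t_1,0)$.

So there is a neighborhood $U$ of $p$ such that, for $q\in U\cap M$, a neighborhood of $t^0$ is a product $U\times\Delta$, with $\Delta$ connected and $v_q$ the first projection, and this product meets $\Pi_q$. Then $\Xi$ descends to the required extension.
\end{proof}

\stat{4.2 Corollary}{The sheaf of meromorphic infinitesimal automorphisms is locally constant on $M$.}

\begin{proof}
Such a field $Y$ satisfies $Y(Z)\cdot\rho_Z+\bar Y(\zeta)\cdot\rho_\zeta=0$ on $\M$. Apply the $n-1$ vector fields tangent to $\M$ that act on $\zeta$ alone. We get a linear system for $Y(Z)$ whose determinant is the complexified Levi determinant. At a generic point this is an identity of the form (4.1).
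\end{proof}

We denote the stalk by $\g$ and its center by $\z$.

\stat{4.3 Lemma}{Every $Y\in\g$ descends to a holomorphic vector field on each reduced chart. In particular, $Y$ is holomorphic at the points of $S$, and $\dim\g<\infty$.}

\begin{proof}
The tangency condition can be written
\[
Y\bar Q(\chi,Z)=\bar Y^\eta(\zeta)-\bar Y^\chi(\zeta)\cdot\bar Q_\chi(\chi,Z),\qquad \zeta=(\chi,\bar Q(\chi,Z)),
\]
where $Y$ acts in $Z$. For all but finitely many $Z_0$, the variety $Q_{Z_0}$ is not contained in the polar set of $Y$. For such a point, choose $\chi_0$ so that the corresponding $\zeta$ is not a pole of $\bar Y$.

The identity shows that $Y$ preserves the analytic algebra generated at $Z_0$ by the Taylor coefficients of $\bar Q(\cdot,Z)$ at $\chi_0$. By Seidenberg's theorem [18], $Y$ preserves the normalization of this algebra, which is $\mathcal O_{X,\pi Z_0}$. The finitely many remaining points are removable, because $X$ is normal and $n\ge2$.
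\end{proof}

Call a marking \emph{rigid} if $G(x)$ is finite for all $x$ outside a nowhere dense definable set, and the same holds with $M$ and $M'$ interchanged.

\stat{4.4 Theorem}{For a rigid marking, every marked equivalence and its inverse have finite continuation.}

\begin{proof}
Stratify $M$ so that, over each open stratum, $G$ is a finite disjoint union of graphs of analytic definable sections. A germ in $G(x)$ gives a continuous local section of $G$, which must coincide with one of these. Thus over each open stratum $G$ consists of the germs of finitely many bounded, definable, real analytic CR maps $f_i$ into $M'$.

Let $\Gamma=\{s=0\}$ be a stratum of dimension $2n-2$. It is not a complex hypersurface. So near a generic point of $\Gamma$ there is a real analytic $(0,1)$ field on $M$ of the form
\[
\bar L=\partial_s+\sum a_j(y,s)\,\partial_{y_j}.
\]
On the side $s>0$, expand $f_i=\sum_\nu c_\nu(y)s^\nu$ by the Puiseux theorem. If $\nu$ were the least nonintegral exponent with $c_\nu\not\equiv0$, the coefficient of $s^{\nu-1}$ in $\bar Lf_i=0$ would be $\nu c_\nu$. This is impossible.

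Hence $f_i$ is real analytic across $\Gamma$. Being CR, it extends holomorphically. By the identity theorem, the extension maps $M$ into $M'$ and preserves the marking. It is generically a local biholomorphism, so on the side $s<0$ it is one of the branches of $G$. Distinct branches remain distinct, and the two sides play the same role. So the branches on the two sides are matched bijectively.

Let $\Sigma$ be the closure of the union of three sets: the strata of dimension at most $2n-3$, the nongeneric points of the strata $\Gamma$, and the critical points of the branches. It is definable and has dimension at most $2n-3$. Over $M\setminus\Sigma$ the branches form a finite covering.
\end{proof}

\stat{4.5 Corollary}{Suppose that $\g=0$, or that $M$ and $M'$ are simply connected and $\z=0$. Then every local equivalence $f$ and its inverse have finite continuation.}

\begin{proof}
By 4.2 Corollary, a basis $Y_i$ of $\g$ and the fields $f_*Y_i$ are globally defined. They form a marking.

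If some $G(x)$ were infinite, it would contain a nonconstant analytic arc $f_t$. For some $t$, the field $(df_t)^{-1}\partial_tf_t$ would be a nonzero infinitesimal automorphism. It commutes with all the $Y_i$, because $(f_t)_*Y_i$ is independent of $t$. This contradicts $\z=0$. So the marking is rigid.
\end{proof}

\section{Equivalences in the presence of a center}

In this section $M$ and $M'$ are simply connected, $f_0$ is a given local equivalence, and $m=\dim\z\ge1$. We identify $\g$ with $\g'$ by means of $f_0$, and we mark by a basis of $\g$.

Let $N$ be the set of $x\in M$ such that all elements of $\z$ vanish at $\pi x$. It is locally the trace of a proper complex analytic set. Put $M_0=M\setminus N$. Let $\G=\G(M,M')$ be the set of triples $(x,x',\gamma)$, where $x\in M_0$ and $\gamma:(X,\pi x)\to(X',\pi'x')$ is a marked isomorphism of reduced germs. We give $\G$ the topology of uniform convergence near $\pi x$. It has projections $\pr:\G\to M_0$ and $\pr':\G\to M_0'$.

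\stat{5.1 Lemma}{Let $K_0$ be a compact subset of a reduced chart $X'$. For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $K\subset K_0$ is connected and $|r'(\xi,\bar\eta)|\le\delta$ for all $\xi,\eta\in K$, then $\operatorname{diam}K<\varepsilon$.}

\begin{proof}
Otherwise a Hausdorff limit gives a nontrivial continuum $K$ on which $r'(\xi,\bar\eta)$ vanishes identically. Put $V=\bigcap_{\eta\in K}Q'_\eta$ and $V^*=\bigcap_{\xi\in V}Q'_\xi$. The complex analytic set $V\cap V^*$ contains $K$, so it has positive dimension. It lies in $\pi'(M')$, which is impossible.
\end{proof}

\stat{5.2 Proposition}{Every $p\in M_0$ is the center of a ball $U$ with the following property. For each marked equivalence $f$ at a point $q\in U\cap M$, the map $\pi'\circ f$ extends to a holomorphic map $F:U\to X'$. Here $X'$ is one of finitely many reduced charts, and $F(U)$ lies in a fixed compact subset. Near each point, $F$ is the composite of $\pi$ with a biholomorphism.}

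\begin{proof}
Choose $Y\in\z$ with $Y(\pi p)\ne0$. Let $\phi_\tau$ and $\phi'_\tau$ be its complex flows on the reduced charts. The relation $r(\xi,\bar\eta)=0$ is preserved by $(\xi,\eta)\mapsto(\phi_\tau\xi,\phi_{\bar\tau}\eta)$. Therefore $\tau\mapsto r(\phi_\tau\pi p,\overline{\pi p})$ is not identically zero, since otherwise the complex orbit of $\pi p$ would lie in $\pi(M)$.

Cover $M'$ by finitely many charts. Fix $\varepsilon>0$ so that each point of $M'$ has its $\varepsilon$-ball well inside one of them, and let $\delta>0$ be small. By Weierstrass preparation there is a ball $U$ about $p$ such that
\[
\mathcal H=\{(\tau,Z,W):|\tau|<\delta,\ Z,W\in U,\ r(\phi_\tau\pi Z,\overline{\pi W})=0\}
\]
is a finite branched covering of $U\times U$. So paths in $U\times U$ lift to $\mathcal H$. Moreover $\mathcal H$ is smooth: with $W=(z,w)$, it is the graph $\bar w=\bar Q(\bar z,\phi_\tau\pi Z)$.

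Near $(0,q,q)$, the germ $F=\pi'\circ f$ satisfies
\[
r'\bigl(\phi'_\tau F(Z),\overline{F(W)}\bigr)=0\quad\text{on }\mathcal H.\tag{5.1}
\]
This identity persists along every path in $\mathcal H$ along which $F$ continues in both variables.

Let $Z(t)$ be a path in $U$ starting at $q$. Suppose that $F$ continues for $t<t_0$, with values in the $\varepsilon$-ball about $F(q)$. By (5.1),
\[
\bigl|r'\bigl(F(Z(t_1)),\overline{F(Z(t_2))}\bigr)\bigr|\le C\delta\qquad(t_1,t_2<t_0).
\]
By 5.1 Lemma, the values stay in the $\varepsilon/2$-ball if $\delta$ is small enough, independently of $f$.

It remains to continue $F$ to $t_0$. Lift the path $(Z(t),q)$ to $\mathcal H$ and let $\tau$ be the final value of the lift. Let $\xi_0$ be a limit point of $F(Z(t))$. Near $(Z(t_0),\xi_0)$ consider the analytic set
\[
\mathcal C=\{(Z,\xi): f(Q_{\phi_\tau\pi Z})\subset Q'_{\phi'_\tau\xi}\text{ near }f(q)\}.
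\]
By (5.1), it contains the germs of the graph of $F$ along a sequence $t\to t_0$. Both projections of $\mathcal C$ are finite, because the Segre maps are finite.

Take an irreducible component through $(Z(t_0),\xi_0)$ that contains infinitely many of these germs. It has dimension $n$. It has degree one over $U$, because $\xi\mapsto Q'_\xi$ is generically injective. Hence it is the graph of a holomorphic map, which continues $F$. The generic fibers of this map are those of $\pi$, so by normality it is $\pi$ followed by a biholomorphism.

The monodromy theorem on $U$ completes the proof.
\end{proof}

An element of $\G$ restricts to ordinary local equivalences at nearby generic points. So the proposition applies to it as well.

\stat{5.3 Lemma}{Let $(x_j,x_j',\gamma_j)\in\G$, with $x_j\to x\in M_0$ and $x_j'\to x'$. Let $F_j$ be the extensions given by 5.2 Proposition. If $x'\in M_0'$, then a subsequence converges in $\G$. If $x'\in N'$, then $F_j$ converges to a constant.}

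\begin{proof}
Pass to a subsequence with $F_j\to F$. In the first case, 5.2 Proposition applies to the inverses too, and the two limits are mutually inverse.

In the second case, the flows fix $F(x)$. Hence (5.1) gives $F(U)\subset Q'_{F(x)}$, and $F$ is nowhere of rank $n$. By the first case, $F(U\cap M)\subset\pi'(N')$. Then (5.1) gives $r'(F(y),\overline{F(y_1)})=0$ for all $y,y_1\in U\cap M$. By 5.1 Lemma, $F$ is constant.
\end{proof}

\stat{5.4 Proposition}{If $\pr$ or $\pr'$ is not proper, then $f_0$ and its inverse have finite continuation.}

\begin{proof}
By symmetry, assume that $\pr$ is not proper. We shall construct a rigid marking preserved by $f_0$.

\step{Step 1. A holomorphic family of contractions}
By 5.3 Lemma, some sequence $F_j$ tends to a constant in $\pi'(N')$. Choose $y\in S$ generic for all the $F_j$, and such that some $Y\in\z$ is transverse to the complex tangent space at $y$. Curve selection gives a definable arc $f_s\in G(y)$, $s>0$, with $f_s(y)\to p'\in N'$. The extensions $F_s$ tend to $\pi'p'$, which we take as the origin of $X'\subset\C^L$.

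After a change of parameter, the frames defining $f_s$ are convergent Laurent series in $s$. By Subsection 3.4, all Taylor coefficients of $F_s$ at $y$ are then meromorphic in $s$ on one disc, with at most a pole at $0$. They are bounded for $s>0$, hence holomorphic.

Near $(0,y,y)$, the hypersurface $\mathcal H$ is a graph $\tau=\tau(Z,\bar W)$. Expand
\[
r'\bigl(\phi'_{\tau(Z,\bar W)}\xi,\overline{F_s(W)}\bigr)
\]
in powers of $\bar W-\bar y$. The coefficients are holomorphic in $(s,Z,\xi)$ on a fixed neighborhood of $(0,y,0)$. By (5.1), their common zero set contains the graphs of the $F_s$. Its fibers over $(s,Z)$ are finite for $s>0$, since the equations say that $Q'_\xi$ contains a piece of $F_s(Q_Z)$.

So an irreducible component of dimension $n+1$ contains the graphs of a sequence $F_{s_j}$ with $s_j\to0$. For generic $Z_0\in M$, this component is finite over the $(s,Z)$-space near $(0,Z_0,0)$, and it is branched only along $s=0$. Replace $s$ by a root. We obtain a holomorphic map $\Psi(s,Z)$ near $(0,Z_0)$, with $\Psi(0,Z)=0$, that is one of the maps $F$ for a sequence of values $s>0$ tending to $0$.

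\step{Step 2. A Hermitian form of finite rank}
Write
\[
r'\bigl(\Psi(s,Z),\overline{\Psi(\bar s,W)}\bigr)=s^\nu R(Z,\bar W)+O(s^{\nu+1}),\qquad R\not\equiv0.
\]
The Hermitian function $R$ vanishes on $\M$. Since $\Psi=O(s)$, it is a finite sum of products of holomorphic functions of $Z$ and antiholomorphic functions of $W$. Thus $R(Z,\bar W)=\langle h(Z),h(W)\rangle$ for a holomorphic map $h$ into a finite-dimensional space with a nondegenerate Hermitian form.

\step{Step 3. The marking}
For a meromorphic map $\kappa$ into a Grassmannian of this space, define, at generic points,
\[
\kappa^\dagger(Z)=\Bigl(\sum_{W\in Q_Z}\kappa(W)\Bigr)^{\perp}.
\]
The relation $W\in Q_Z$ is symmetric, so $\kappa\subset\kappa^{\dagger\dagger}$ and $\kappa^{\dagger\dagger\dagger}=\kappa^\dagger$. Put $\kappa_1=(\C h)^\dagger$ and $\kappa_2=\kappa_1^\dagger$. Then $\kappa_1=\kappa_2^\dagger$ and $h\in\kappa_1$.

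The sum above is spanned by finitely many derivatives along $Q_Z$ at one generic point $W$. Hence, in affine charts of the Grassmannians, the pair $(\kappa_1,\kappa_2)$ satisfies an identity of the form (4.1) at generic points of $M$. The two relations between $\kappa_1$ and $\kappa_2$ persist under continuation and under local equivalences. By 4.1 Proposition and simple connectivity, $\kappa_1$ extends meromorphically to a neighborhood of $M$. In the same way, $\kappa_1'=\kappa_1\circ f_0^{-1}$ extends to a neighborhood of $M'$.

The map $\kappa_1$ has generic rank $n$. Indeed, if it were constant along a curve $Z(t)$ through a generic point, the varieties $Q_{Z(t)}$ would fill an open set on which $h(W)\perp h(Z(0))$. This contradicts $R\not\equiv0$.

Use $\kappa_1$ and $\kappa_1'$ as a new marking. At a point $x$ where $\kappa_1$ is an immersion, a marked equivalence is determined by its value. This value is an isolated point of the definable set $\{\kappa_1'=\kappa_1(x)\}$. So the marking is rigid, and 4.4 Theorem applies.
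\end{proof}

\stat{5.5 Proposition}{If $\pr$ and $\pr'$ are proper, then $f_0$ and its inverse have finite continuation.}

\begin{proof}
\leavevmode
\step{Step 1. The structure of $\G$}
Suppose that $\gamma_j\to\gamma$. We claim that $\gamma_j=\exp(a_j)\gamma$ for large $j$, where $a_j\in\z$ and $a_j\to0$.

At a nearby generic point $y$, the maps lift to germs $f_j\to f$ in $G(y)$. Since $G(y)$ is definable, $f_j$ is joined to $f$ by a short definable arc in $G(y)$. As in 4.5 Corollary, this arc is tangent to the orbits of $\z$. The action of $\z$ on $2$-jets is locally free, and the claim follows.

Thus $\G$ is covered by local models
\[
\{(y,y',a):\ \exp(a)\gamma(\pi y)=\pi'y',\ a\in\z\text{ small}\}.\tag{5.2}
\]
Each is a finite branched covering of an open subset of $M\times\z$, with branching in real codimension two. The coordinates $a$ of two models differ by locally constant translations. These translations define a class $\varpi\in H^1(\G;\z)$.

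The projections of $\G$ are open and proper, hence surjective. By composition, $\G(M,M)$ and $\G(M',M')$ have proper projections too.

Let $\G^\circ$ be the part of $\G$ with $x\notin B$ and $x'\notin B'$. Its elements are ordinary local equivalences. They are determined by their $1$-jets, by Cartan's uniqueness argument, because the marked automorphisms fixing a point form a compact group. So $\G^\circ$ is homeomorphic to the closure of the set of $1$-jets of $G$, taken over $(M_0\setminus B)\times(M_0'\setminus B')$. This is a definable set. Consequently the group $\Lambda\subset\z$ of periods of $\varpi$ on $\G^\circ$ is finitely generated. Our aim is to show that it is discrete.

\step{Step 2. A relation among the periods}
Fix a basis of $\z$ and put $\mu=\varpi_1\cup\dots\cup\varpi_m$. For any additive map $\lambda:\z\to\R$, not necessarily continuous, there is a class $\lambda\varpi\in H^1(\G;\R)$.

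By (5.2) and properness, the preimage under $\pr$ of a subanalytic $j$-chain in general position is an oriented $(j+m)$-chain. This operation commutes with the boundary. Therefore
\[
\sigma_\lambda(c)=\langle\mu\cup\lambda\varpi,\pr^{-1}(c)\rangle
\]
is a homomorphism $H_1(M_0)\to\R$. Define $\varpi'$, $\mu'$ and $\sigma'_\lambda$ in the same way from $\G(M',M')$. The homology class of a generic fiber $E$ of $\G(M',M')\to M_0'$ is independent of the base point. Its volume $v=\langle\mu',E\rangle$ is positive.

Let $c$ be a generic loop in $\G^\circ$ with period $a$ and projections $c_1$ in $M_0$ and $c_2$ in $M_0'$. Composition with the germs along $c$ identifies the cycle over $c_2$ in $\G(M',M')$ with the cycle over $c_1$ in $\G$. On this cycle,
\[
\varpi=\varpi'+a\epsilon,
\]
where $\epsilon$ is the pullback of the generator of $H^1(S^1)$. Expanding the cup product gives
\[
\sigma_\lambda(c_1)-\sigma'_\lambda(c_2)=\pm\bigl(v\lambda(a)-\ell_\lambda(a)\bigr).\tag{5.3}
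\]
Here $\ell_\lambda(a)=\sum_i\pm a_i\langle\mu'_i\cup\lambda\varpi',E\rangle$, and $\mu_i'$ is $\mu'$ with the $i$-th factor omitted. So $\ell_\lambda$ is $\R$-linear and independent of $c$. If $m=1$, then $\ell_\lambda(a)=a\lambda(v)$.

\step{Step 3. Vanishing of $\sigma_\lambda$ and $\sigma'_\lambda$}
The same argument applies to both, so we treat $\sigma_\lambda$. Since $M$ is simply connected, $H_1(M_0)$ is generated by the meridians of the strata $\Gamma$ of $N$ of dimension $2n-3$. Let $p$ be a generic point of such a stratum. Near $p$, the set $\Gamma$ is a real hypersurface of a complex hypersurface $A$ such that $\z$ vanishes on $\pi(A)$. Both $X$ and $\pi(A)$ are smooth at $\pi p$, and $A\not\subset Q_p$.

We first show that $m=1$. The Segre varieties of the points of $A$ are invariant under $\z$. Hence the divisor $Q_W\cap A$ is constant along the complex orbits of $\z$.

Suppose that $W\in A$ and $Q_W\cap A=Q_p\cap A$. Then $p\in Q_W$, so $W\in Q_p$, so $W\in Q_W$; that is, $W\in M$. Thus the fiber of $W\mapsto Q_W\cap A$ through $p$ meets $A$ in a discrete set. It follows that all nearby fibers have dimension at most one. Any two nonzero elements of $\z$ are therefore related by $Y_2=gY_1$ with $g$ meromorphic. Applying $\partial\rho$ shows that $g$ is real on $M$, hence constant. So $\z=\R Y$.

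Next we find circle actions. For generic $x$, the fiber $\pr^{-1}(x)$ is a finite union of circles. They project to closed orbits of $Y$ in $M'$, with total period $v$. As $x\to N$, these orbits approach $N'$, because $\pr'$ is proper. So they shrink to points.

If one of them, of period $l$, is close to $p'\in N'$, then $\phi_l'$ is the identity on an open set, and hence near $\pi'p'$. Thus $Y$ generates a circle action on the chart at $p'$, whose period $T'$ divides $l$. The same reasoning for $\G(M,M)$ gives a circle action near $\pi p$, say of period $T$. Choose linearizing coordinates $(h,t)\in\C\times\C^{n-1}$ on $X$, so that $Y=\pm(2\pi i/T)\,h\,\partial_h$.

We claim that $T'/T\in\Q$. Apply definable triviality and the Puiseux theorem, moving $p$ within $\Gamma$ if necessary. We find a simply connected one-sided neighborhood $\Omega$ of $\pi(\Gamma)$ in $\{h=0\}$, near $\pi p$, with the following properties. Here $d(t)$ is the distance to $\pi(\Gamma)$.
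\begin{enumerate}
\item The set $\pi(M)$ contains circles $\{|h|=\psi(t)\}$, $t\in\Omega$, where $\psi\asymp d^{q_0}$ and $q_0$ is a positive rational number.
\item The closed orbits in $M'$ that lie over these circles form finitely many continuous definable families. Each family tends to a point $p'\in N'$ as $t\to\pi p$.
\end{enumerate}
Fix one family. Let $e$ be a nonzero holomorphic eigenfunction of the circle action at $\pi'p'$, of integer weight $k\ne0$. Continue one isomorphism $\gamma$ of the family over the universal covering of the circles in (1), with values in the chart at $p'$. For $\alpha=\pm kT/T'$, the function $(e\circ\gamma)h^{-\alpha}$ is annihilated by $Y$. So it is a holomorphic function $g(t)$ on $\Omega$.

Now $|e\circ\gamma|$ is the value of $|e|$ on the orbit in (2), which is a definable function of $t$. Hence $|e\circ\gamma|\asymp d^{q}$ near a generic point of $\pi(\Gamma)$, with $q\in\Q$. It follows that $|g|\asymp d^{q-\alpha q_0}$. Neither $g$ nor $1/g$ can tend to zero along an open piece of a real hypersurface. So $\alpha=q/q_0$, and the claim follows.

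Consequently $v\in\Q T$. A generic closed orbit $c_1$ near $p$ has period $l\in\mathbb Z T$, and it is homologous to a nonzero multiple of the meridian. It lifts to a loop in $\G^\circ$ with $c_2$ constant and $a=\pm l$. By (5.3),
\[
\sigma_\lambda(c_1)=\pm\bigl(v\lambda(l)-l\lambda(v)\bigr)=0,
\]
since $l/v$ is rational. This proves that $\sigma_\lambda=0$.

\step{Step 4. Conclusion}
By (5.3), every additive $\lambda$ agrees on $\Lambda$ with an $\R$-linear function. An additive map can take arbitrary values on a $\mathbb Z$-basis of $\Lambda$. So such a basis is linearly independent over $\R$, and $\Lambda$ is discrete.

We may assume that $f_0\in\G^\circ$. Integrating $\varpi$ on the component of $f_0$ gives a map $\Theta$ into $\z/\Lambda$, which is constant under analytic continuation. Let $\mathcal L$ be the component of its level set through $f_0$.

Over a compact subset of $M_0$, finitely many models (5.2) cover $\G$. Each meets $\G^\circ$ in finitely many components, on which $\Theta=a+\text{const}$. Since $\Lambda$ is discrete, $\mathcal L$ lies in finitely many slices $\{a=\text{const}\}$ of each model.

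Let $\Sigma$ be the union of $N$, $B$ and $\pr(\overline{\mathcal L}\setminus\G^\circ)$. It is closed. Locally in $M_0$, it is contained in finitely many analytic sets of dimension at most $2n-3$. Over $M\setminus\Sigma$, the set $\mathcal L$ is a finite covering. So $f_0$ has finite continuation. By symmetry, so does its inverse.
\end{proof}

\section{Extension to a proper correspondence}

It remains to fill in the boundary correspondence.

\stat{6.1 Lemma}{If a local equivalence $f$ and its inverse have finite continuation, then $f$ extends to a proper holomorphic correspondence between $D$ and $D'$.}

\begin{proof}
Let $f_1,\dots,f_k$ be the branches of $f$ over $M\setminus\Sigma$. Their symmetric polynomials are bounded CR functions on $M\setminus\Sigma$. By the removability theorem of Harvey and Polking [13], they are CR on $M$. By the Hartogs--Bochner theorem, they extend to bounded holomorphic functions on $D$.

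These functions define an irreducible analytic set $T\subset D\times\C^n$ that is finite and proper over $D$. Near $M\setminus\Sigma$, it is the union of the graphs of the $f_i$. The inverse of $f$ gives a set $T'\subset\C^n\times D'$ in the same way. Removing closed sets of zero $(2n-2)$-measure does not disconnect the two coverings. So, generically, the branches of $f^{-1}$ are the inverses of the $f_i$.

Let $\widetilde T$ be the normalization of $T$, and let $g:\widetilde T\to\C^n$ be the second projection. By the maximum principle, $g(\widetilde T)$ lies in the convex hull of $M'$. An open subset of $M'$ lies on the boundary of this hull. A branch $f_i$ with value at a generic point of that subset must send the side of $D$ to the side of $D'$. By connectedness, all branches do so.

Let $P$ be a component of $g^{-1}(D')$ that contains a piece of such a graph. By the identity theorem, $P$ maps into $T'$. We show that its boundary $\partial P$ in $\widetilde T$ is empty.

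Suppose first that $\partial P$ has dimension $2n-1$. At a generic point of it, $g$ is locally biholomorphic and takes a value in $M'\setminus\Sigma'$. But over such a value, $T'$ has all its boundary points in $M\times M'$, whereas $T$ lies over $D$. This is a contradiction. Hence $\partial P$ has codimension at least two. Therefore $P$ is dense, and $g(\widetilde T)\subset\overline{D'}$.

Now suppose that $\xi\in\partial P$, and put $x'=g(\xi)$. Lift a generic complex line through the image of $\xi$ in $D$. This gives a small analytic disc through $\xi$ whose boundary lies in $P$. Its image under $g$ lies in $\overline{D'}$, passes through $x'$, and has its boundary in $D'$. Translate this image along the inner normal and apply the continuity principle. It follows that every holomorphic function on $D'$ extends across $x'$.

So $T'$ extends to an analytic set that is finite over a neighborhood of $x'$. Since $P$ is dense, this extension contains the image of a neighborhood of $\xi$. Thus $g$ is finite at $\xi$, and hence open there. This contradicts $g(\widetilde T)\subset\overline{D'}$.

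We conclude that $T\subset T'$, and by symmetry $T=T'$. This set lies in $D\times D'$ and is proper over both factors. By the identity theorem, it contains the graph of the given germ $f$ on the side of $D$.
\end{proof}

We can now prove the two theorems of the introduction together.

\stat{6.2 Theorem}{Let $D,D'\subset\C^n$ be bounded domains with connected smooth real analytic boundaries. Assume that both boundaries are simply connected, or that $\g=0$. Then every local equivalence from $\partial D$ to $\partial D'$ extends to a proper holomorphic correspondence.}

\begin{proof}
If $\g=0$, or if the boundaries are simply connected and $\z=0$, the equivalence and its inverse have finite continuation by 4.5 Corollary. In the remaining case the same holds by 5.4 Proposition or 5.5 Proposition. Now apply 6.1 Lemma.
\end{proof}

By 4.2 Corollary and 4.3 Lemma, the hypothesis of Theorem 2 is equivalent to $\g=0$. So Theorems 1 and 2 are proved.

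\end{document}
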